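\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Uniqueness for cyclic systems]{Oscillation theory and the Krein--de~Branges
uniqueness theorem for cyclic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A semibounded canonical system is determined by its $m$ function, however singular its
coefficients are. We extend this to the equations $D_{\mu_N}\cdots D_{\mu_1}u=zu$ of any
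order $N\ge 3$, where uniqueness can fail. We prove that it holds, among all equations of
this form, if the eigenvalue count grows at a definite rate and is spread over the
interval without concentrating at points. This covers all positive integrable
coefficients, and also purely singular ones such as Bernoulli and Gibbs measures.
\end{abstract}
\maketitle

\section{Introduction}
By a \textit{cyclic system} of size $N$ we mean the equations
\begin{equation}
\label{cyc}
u_j'=a_j(x)u_{j+1}\quad (1\le j<N),\qquad u_N'=za_N(x)u_1
\end{equation}
on a bounded interval $[0,L]$, with measurable coefficients $a_j\ge 0$, normalized by
$a_1+\dots+a_N=1$. The normalization only fixes the independent variable. If
$\mu_1,\dots,\mu_N$ are finite continuous measures on $[0,1]$ and $D_\mu=d/d\mu$, then
\begin{equation}
\label{scalar}
D_{\mu_N}\cdots D_{\mu_1}u=zu
\end{equation}
takes the form \eqref{cyc} in the variable $x=\sum\mu_j([0,\xi])$, with $a_j=d\mu_j/dx$.
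Point masses correspond to intervals on which some $a_j$ equals $1$. The cubic string and
the Euler--Bernoulli beam are examples, with $N=3$ and $N=4$.

We write $T(I;z)$ for the transfer matrix of \eqref{cyc} across an interval $I$, and
$T(x;z)=T([0,x];z)$. The role of the $m$ function is played by the \textit{Weyl matrix}
$M(z)$ of Yurko \cite{Yur}. This is the unique upper triangular meromorphic matrix with
ones on the diagonal for which $T(L;z)M(z)$ is lower triangular. So its $k$th column is
the initial value of a solution with $u_1(L)=\dots=u_{k-1}(L)=0$.

For $N=2$ we are dealing with Krein strings. Remling and Scarbrough \cite[Section 5]{RS}
bring canonical systems with non-negative spectrum to this form (up to signs), and they
show that the transfer matrices can have any exponential order between $0$ and $1/2$. The
central theorem of the subject, due to Krein and de~Branges \cite{dB,DM,Rem}, says that
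the $m$ function determines the coefficients in all these cases. Its depth lies mainly in
the orders below $1/2$. Here the measures are mutually singular, there is no travel time,
and one has no obvious way of matching the points of two systems with the same $m$
function.

For $N\ge 3$ the corresponding statement is false. Let $E_j=e_je_{j+1}^t$ for $j<N$ and
$E_N=ze_Ne_1^t$, so that \eqref{cyc} reads $u'=\sum a_jE_ju$. An interval of length $c$
with $a_j=1$ has the transfer matrix $1+cE_j$, and
\[
(1+E_1)(1+2E_2)(1+E_1)=(1+E_2)(1+2E_1)(1+E_2).
\]
Such braid relations, and their infinite iterates, have been studied by Lam and
Pylyavskyy \cite{LP}.

There is an extensive inverse theory for higher order equations. It includes the work of
Leibenzon \cite{Lei}, Beals, Deift, and Tomei \cite{BDT}, Yurko \cite{Yur}, and, for
beams, Barcilon \cite{Bar}. Andersson \cite{And} recovers a self-adjoint equation from its
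spectral measure, and Bondarenko \cite{Bon} allows distributions in the lower order terms.
In these results the leading coefficient and the weight are constant, or are smooth enough
to be made constant by a Liouville transformation. At the other extreme, problems with
finitely many point masses can be solved algebraically \cite{LS}. We are not aware of a
published uniqueness theorem for \eqref{scalar} with $N\ge 3$ unknown measures that goes
beyond these situations.

Our aim is to prove one. The hypothesis concerns only the distribution of the eigenvalues.
We will see that the entry $T_{11}(I;z)$ has only negative zeros $-\lambda_n(I)$, so
\[
V_I(r):=\log T_{11}(I;r)=\sum_n\log\left(1+\frac{r}{\lambda_n(I)}\right),\quad r>0,
\]
is a smoothed eigenvalue counting function for the interval $I$. It differs from
$\log\|T(I;r)\|$ by $O(\log r)$. Put $V=V_{[0,L]}$. We call the system \textit{diffuse} if
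$V\not\equiv 0$ and
\begin{align}
\label{D1}
&\liminf_{r\to\infty}V(Kr)/V(r)>1 &&\text{for some }K>1,\\
\label{D2}
&\liminf_{r\to\infty}V_I(r)/V(r)>0 &&\text{for all }I\text{ with }|I|>0,\\
\label{D3}
&\eta(I):=\limsup_{r\to\infty}V_I(r)/V(r)\to 0 &&\text{as }|I|\to 0 .
\end{align}
The last two conditions say that every interval carries a positive share of the
eigenvalues, and no point does.

\begin{Theorem}
\label{Tmain}
Let $N\ge 3$, let $a$ be a diffuse system on $[0,L]$, and let $\wt a$ be an arbitrary
cyclic system of the same size on $[0,\wt L]$. If $M=\wt M$, then $\wt L\ge L$,
$\wt a=a$ almost everywhere on $(0,L)$, and $\wt a_N=1$ almost everywhere on $(L,\wt L)$.
\end{Theorem}

The extra interval cannot be ruled out, since its transfer matrix is lower triangular. It
is a point mass sitting at a fixed end. Note that nothing is assumed about the second
system.

The next two results show that the hypothesis is easy to meet. The first one deals with
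the maximal order $1/N$.

\begin{Theorem}
\label{Ttype}
For every cyclic system,
\[
\lim_{r\to\infty}r^{-1/N}V_I(r)=\int_I(a_1\cdots a_N)^{1/N}\,dx .
\]
In particular, the system is diffuse if there is no interval on which $a_1\cdots a_N=0$
almost everywhere.
\end{Theorem}

So Theorem \ref{Tmain} applies to \eqref{scalar} whenever the $\mu_j$ have almost
everywhere positive densities, and they may have singular parts in addition. More
importantly, it also applies at every smaller positive order.

\begin{Theorem}
\label{Tsing}
Let $\mu_1,\dots,\mu_N$ be finite non-zero measures on $[0,1)$. Suppose that there are
$c,\rho>0$ and a finite measure $\nu$ such that
\[
\mu_j(J)\ge c\mu_j(I),\qquad
c\,\nu(I)\le\bigl(\mu_1(I)\cdots\mu_N(I)\bigr)^{\rho}\le\nu(I)/c
\]
for all dyadic intervals $I$, both halves $J$ of $I$, and all $j$. Then \eqref{scalar} is
diffuse, and its transfer matrix has order $\rho$.
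\end{Theorem}

For example, let $\mu_j$ be the Bernoulli measure that divides the mass of each dyadic
interval in the ratio $p_j:(1-p_j)$, with any $p_j\in(0,1)$. Then $\rho$ is the solution
of $(\prod p_j)^\rho+(\prod(1-p_j))^\rho=1$, and all values $0<\rho\le 1/N$ occur. For
$N=2$, this is the familiar exponent of a self-similar string \cite{SV}. More generally,
the $\mu_j$ can be Gibbs measures of arbitrary H\"older potentials on the binary shift
\cite{Bow}. In all these cases, the Weyl matrix determines all $N$ measures up to a common
change of variable.

Since the second system in Theorem \ref{Tmain} is unrestricted, we also obtain an ordering
theorem in the style of de~Branges, and the continuity of the inverse map. We give the set
of coefficient functions on $[0,L]$ the weak $*$ topology, in which it is compact and
metrizable.

\begin{Corollary}
\label{Cor}
Let $N\ge 3$.

(a) If $a$ is diffuse and $T(L;z)=X_2(z)X_1(z)$, with $X_1,X_2$ transfer matrices of
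cyclic systems, then $X_1(z)=T(x;z)$ for some $x$.

(b) If $a$ is diffuse and the transfer matrices across $[0,L]$ of systems $a^{(n)}$
converge to that of $a$, then $a^{(n)}\to a$.

(c) The systems that are determined by $T(L;z)$ form a dense $G_\delta$ set.
\end{Corollary}

We do not have a condition that is both necessary and sufficient for uniqueness, and
Theorem \ref{Tmain} says nothing about systems of order zero.

Here is the plan of the proof. A point of a cyclic system comes with $N-1$ entire
functions, the leading principal minors of $T(x;z)$, and each of them suggests its own way
of matching the points of two systems. We must show that these suggestions agree. In
Section 2, we use oscillation theory to locate the zeros of the minors. Section 3 proves a
maximum principle that couples the $N-1$ quotients of minors. In Section 4, we combine it
with a Harnack type argument and prove Theorem \ref{Tmain}. The remaining results are
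proved in Section 5.

\section{Oscillation theory}
Let $A^{(k)}$ be the $k$th exterior power of a matrix $A$, and let $\Delta_k(A)$ be its
leading principal $k\times k$ minor. Our matrices have determinant $1$, so
$\Delta_0=\Delta_N=1$. The function $k\mapsto\log\|A^{(k)}\|$ is then concave and vanishes
at $k=0,N$. Hence
\begin{equation}
\label{2.1}
\tfrac1N\log\|A\|\le\log\|A^{(k)}\|\le N\log\|A\|,\quad 1\le k\le N-1 .
\end{equation}
From now on $k$ is in this range. We put $\epsilon_k=(-1)^{k-1}$ and
\[
\Gamma_k=\{z\in\R:\epsilon_kz\le 0\},\qquad \Pi_k=\{z\in\C:\epsilon_k\Re z\le 0\} .
\]

If $z=\zeta^N$, then $v_j=\zeta^{1-j}u_j$ solves
\begin{equation}
\label{2.2}
v_j'=\zeta a_jv_{j+1},\quad j\bmod N .
\end{equation}
So $\|T(I;z)\|\le|z|\exp(|I||z|^{1/N})$ for $|z|\ge 1$. At $z=0$ the transfer matrix is
upper triangular with ones on the diagonal, so $\Delta_k(T)=1$ there.

The Picard series shows that $T$ depends continuously on $a$ in the weak $*$ topology,
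locally uniformly in $z$. Step functions whose values are standard unit vectors are dense.
Thus every transfer matrix is a limit of finite products of factors $1+cE_j$, $c\ge 0$.

The following fact belongs to the circle of ideas of Gantmacher and Krein \cite{GK}. We
prove it with a variation diminishing angle that makes sense for complex $z$.

\begin{Lemma}
\label{L2.1}
If $T$ is a transfer matrix, then all zeros of $\Delta_k(T)$ lie on $\Gamma_k$.
\end{Lemma}
\begin{proof}
Fix $z\notin\Gamma_k$. Extend a vector $u\in\C^N\setminus\{0\}$ to a two-sided sequence by
$u_{i+N}=zu_i$, and delete the zero terms. Let $\theta(u)$ be the sum, over one period, of
the angles in $[0,\pi]$ between consecutive terms.

The matrix $1+cE_j$ replaces $u_i$ by $u_i+cu_{i+1}$ for $i\equiv j$. Inserting this number
between $u_i$ and $u_{i+1}$ does not change the sum of the angles, and then deleting $u_i$
cannot increase it. So $\theta((1+cE_j)u)\le\theta(u)$.

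If $u$ is in the span of $e_1,\dots,e_k$, then $\theta(u)<k\pi$. Indeed, there are at most
$k$ angles, and $k$ angles equal to $\pi$ would force $(-1)^kz>0$.

Now let $c>0$ and
\[
S=1+c(E_1+\dots+E_{N-1})=(1+cE_{N-1})\cdots(1+cE_1).
\]
If $v\ne0$ has $v_1=\dots=v_m=0$, then $y=S^{-1}v$ satisfies $y_i=-cy_{i+1}$ for $i\le m$.
So either $\theta(y)\ge m\pi$ or $y_1=\dots=y_{m+1}=0$. Since $S^{-1}$ does not decrease
$\theta$, it follows that $\theta(S^{-N}v)\ge k\pi$ whenever $v\neq0$ and
$v_1=\dots=v_k=0$.

Let $T$ be a finite product of factors $1+c_iE_{j_i}$. If $\Delta_k(S^NT)=0$, then some
non-zero $u$ in the span of $e_1,\dots,e_k$ is mapped by $S^NT$ to such a $v$. This gives
the contradiction $k\pi\le\theta(Tu)\le\theta(u)<k\pi$. Hurwitz's theorem now lets us send
$c\to0$ and then pass to general $T$.
\end{proof}

Since the order is less than $1$, we have
$\Delta_k(T)=\prod(1+\epsilon_kz/\lambda_n)$ with $\lambda_n>0$. In particular,
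$|\Delta_{k\pm1}(T)|\ge 1$ on $\Pi_k$. Also, $V$ is concave, so $V(tr)\le tV(r)$ for
$t\ge1$.

Next, we show that away from its zeros, $\Delta_k$ controls all $k\times k$ minors and is
almost multiplicative. For $|z|\ge 2$, $z\notin\Gamma_k$, let
\[
\kappa_k(z)=|z|^2/\dist(z,\Gamma_k)\ge 2 .
\]

\begin{Lemma}
\label{L2.2}
If $T,T_1,T_2$ are transfer matrices, then
\[
1\le\|T^{(k)}\|\le\kappa_k^C|\Delta_k(T)|,\qquad
\kappa_k^{-C}\le\left|\frac{\Delta_k(T_2)\Delta_k(T_1)}{\Delta_k(T_2T_1)}\right|
\le\kappa_k^C .
\]
Here $C$ depends only on $N$ and on a bound for the lengths of the intervals.
\end{Lemma}
\begin{proof}
Put $w=\epsilon_kz$ and $e=e_1\wedge\dots\wedge e_k$. We have $(1+cE_j)^{(k)}=1+cD_j$.
Here $D_j$ acts on the standard basis vectors, which we view as $k$-element subsets of
$\mathbb Z/N\mathbb Z$, by moving the element $j+1$ to $j$. The result is zero if this
move is not possible, and there is an extra factor $w$ if $j=N$. In particular, the
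entries of $T^{(k)}$ are power series in $w$ with non-negative coefficients.

Let us insert a factor $1+cE_j$ somewhere into a product of transfer matrices. This
multiplies $\Delta_k$ by a function $1+cg(w)$, which by Lemma \ref{L2.1} has no zeros off
$\Gamma_k$ for any $c\ge0$. So $1+cg$ omits $(-\infty,0]$ there. If we insert $m$ factors,
one at a time, then the argument of $\Delta_k$ changes by at most $m\pi$. Divide by $c^m$
and let $c\to\infty$. By Hurwitz's theorem, we obtain the following. If $f$ arises from
$\Delta=\langle e,T_2^{(k)}T_1^{(k)}e\rangle$ by inserting $m$ matrices $D_j$ before,
between, or after the two factors, then $h=f/\Delta$ either vanishes identically or is
zero free off $\Gamma_k$, with $|\arg h|\le m\pi$.

In the second case, $h^{\pm1/(2m)}$ are functions of $\sqrt w$ with non-negative real part
on the right half plane, and they are positive at $1$. The Schwarz lemma gives
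\begin{equation}
\label{2.3}
\left|\frac{h(w)}{h(1)}\right|^{\pm1}\le
\left(\frac{2(1+|w|)}{\Re\sqrt w}\right)^{2m}\le\kappa_k^{C} .
\end{equation}
At $w=1$, all minors are bounded and the leading principal ones are at least $1$.

Any subset can be moved to any other one by a bounded number of moves. So every entry of
$T^{(k)}$, multiplied by a suitable non-negative power of $w$, is a function $f$ as above.
Together with \eqref{2.1}, this proves the first claim. The product
$(D_k\cdots D_1)(D_{k+1}\cdots D_N)$ maps $e$ to $we$ and annihilates the other basis
vectors. So $f=w\Delta_k(T_2)\Delta_k(T_1)$ is also admissible, and \eqref{2.3} gives the
second claim.
\end{proof}

We record some consequences of Lemma \ref{L2.2}, of \eqref{2.1}, and of the positivity of
the Taylor coefficients. If $|z|=r\ge2$ and $I,J$ are adjacent intervals, then
\begin{gather}
\label{2.4}
\log\|T(I;z)\|\le V_I(r)+C\log r,\\
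\label{2.5}
\log\Delta_k(T(I;\epsilon_kr))\ge\log\|T(I;r)^{(k)}\|-C\log r\ge
\tfrac1NV_I(r)-C\log r,\\
\label{2.6}
V_I(r)+V_J(r)\le V_{I\cup J}(r)\le V_I(r)+V_J(r)+C\log r .
\end{gather}

\section{A maximum principle}
In this section, we consider two systems of size $N\ge3$ with the same Weyl matrix $M$.
Let $X=T(L)$ and $\wt X=\wt T(\wt L)$. The entire matrix function
$\wt XX^{-1}=(\wt XM)(XM)^{-1}$ is lower triangular. Its diagonal entries are zero free,
of order less than $1$, and equal to $1$ at $z=0$, so they are identically $1$. Therefore
\[
\Delta_k(X)=\Delta_k(\wt X)=:\delta_k,
\]
and in particular both systems have the same function $V$. We assume that it satisfies
\eqref{D1}, which implies that $\log r=o(V(r))$. Nothing else is assumed for now, so all
results of this section remain valid when the two systems are exchanged.

Fix $s\in[0,L]$, $t\in[0,\wt L]$, and write $X=ZY$, $\wt X=\wt Z\wt Y$, with $Y=T(s)$,
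$\wt Y=\wt T(t)$. We want to estimate the quotients
\[
q_k(z)=\frac{\Delta_k(\wt Y)}{\Delta_k(Y)},\qquad q_0=q_N=1 .
\]
Constants may depend on the two systems, but never on $s$ or $t$.

The function $q_k$ has poles on $\Gamma_k$, so the ordinary maximum principle does not
apply. We will see that these poles are controlled by the two neighbors $q_{k\pm1}$. Let
$\kappa(z)=|z|^2/|\Im z|$; all estimates are for $|z|\ge2$.

\begin{Lemma}
\label{L3.1}
(a) For $z\notin\R$ we have $\|\wt YY^{-1}\|\le\kappa^C\max_j|q_j/q_{j-1}|$.

(b) For each $k$ there are meromorphic matrix functions $Q_k,Q_k^\sharp$, real on the real
axis, with the following properties. The function $Q_k$ is holomorphic off $\Gamma_k$, and
\begin{equation}
\label{3.1}
\kappa_k^{-C}|q_k|\le\|Q_k\|\le\kappa_k^C|q_k|,\qquad
\|Q_k\|\,\|Q_k^\sharp\|\le\kappa^C|q_{k-1}q_{k+1}| .
\end{equation}
The sum $F_k=Q_k+Q_k^\sharp$ is holomorphic near $\Pi_k$, and on $\Pi_k$ we have
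\begin{equation}
\label{3.2}
\log\|F_k(z)\|\le CV(|z|)\le C'|z|^{1/N} .
\end{equation}
\end{Lemma}
\begin{proof}
Let $M_j$ be the columns of $M$. The matrix $ZYM$ is lower triangular, with leading
principal minors $\delta_j$. Let $f$ be a row vector, and apply the first $j-1$ rows of
$Z$ and $f$ to the vectors $YM_1,\dots,YM_j$. The resulting determinant equals
$\delta_{j-1}fYM_j$. Since $M_1\wedge\dots\wedge M_j=e_1\wedge\dots\wedge e_j$, Lemma
\ref{L2.2} shows that
\[
\|YM_j\|\le\frac{\|Z^{(j-1)}\|\,\|Y^{(j)}\|}{|\delta_{j-1}|}
\le\kappa^C\left|\frac{\Delta_j(Y)}{\Delta_{j-1}(Y)}\right| .
\]
In other words,
\begin{equation}
\label{3.3}
YM=U\diag\bigl(\Delta_j(Y)/\Delta_{j-1}(Y)\bigr),\qquad\|U^{\pm1}\|\le\kappa^C ;
\end{equation}
the bound on $U^{-1}$ holds because $\det U=1$. There is an analogous formula for
$\wt YM$, and (a) follows.

Let $\gamma_j$ be the rows of $M^{-1}$, and put
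$\alpha=\gamma_1\wedge\dots\wedge\gamma_{k-1}$ and $\mu=M_{k,k+1}$. Let
$e=e_1\wedge\dots\wedge e_k$ and $e'=e_1\wedge\dots\wedge e_{k-1}\wedge e_{k+1}$. We define
the rank one matrices
\begin{align*}
Q_k&=\wt Y^{(k)}\,e\,(\alpha\wedge\gamma_k)\,(Y^{-1})^{(k)},\\
Q_k^\sharp&=\wt Y^{(k)}\,(e'+\mu e)\,(\alpha\wedge\gamma_{k+1})\,(Y^{-1})^{(k)} .
\end{align*}
Since $M^{-1}=(XM)^{-1}X$, the product $\gamma_1\wedge\dots\wedge\gamma_j$ is the exterior
product of the first $j$ rows of $X$, divided by $\delta_j$. So
$Q_k=(\wt Y^{(k)}e)(e^tZ^{(k)})/\delta_k$, and the claims on $Q_k$ follow from Lemmas
\ref{L2.1}, \ref{L2.2}. Next, $e'+\mu e=M_1\wedge\dots\wedge M_{k-1}\wedge M_{k+1}$, so
\eqref{3.3} gives $\|Q_k^\sharp\|\le\kappa^C|q_{k-1}q_{k+1}/q_k|$. This proves \eqref{3.1}.

Finally,
\[
F_k=\wt Y^{(k)}\bigl[\,e\,(\alpha\wedge(\gamma_k+\mu\gamma_{k+1}))
+e'\,(\alpha\wedge\gamma_{k+1})\bigr](Y^{-1})^{(k)} .
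\]
The rows $\gamma_k+\mu\gamma_{k+1}$ and $\gamma_{k+1}$ lie in the span of the first $k+1$
rows of $X$, and their first $k+1$ entries are those of $e_k^t$ and $e_{k+1}^t$. By
Cramer's rule, their remaining entries are minors of $X$ divided by $\pm\delta_{k+1}$. So
the entries of $\delta_{k-1}\delta_{k+1}F_k$ are polynomials in those of $X,Y,\wt Y$. As
$|\delta_{k\pm1}|\ge1$ on $\Pi_k$, we obtain \eqref{3.2} from \eqref{2.4}, \eqref{2.6}.
\end{proof}

Suppose that $q_{k-1}q_{k+1}$ is under control. Then \eqref{3.1} says that $Q_k$ and
$Q_k^\sharp$ are never large simultaneously, a situation familiar from de~Branges's proof
of his ordering theorem \cite{dB}. So the set where $F_k$ is large should split into a part
that comes from $Q_k$ and a part that comes from $Q_k^\sharp$. By keeping only the first
part, we get a substitute for $\|Q_k\|$ without poles. The only danger is that the two
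parts could be joined very close to the real axis, where \eqref{3.1} is useless. We
now rule this out. Write
\[
\Pi_k(R_1,R_2)=\{z\in\Pi_k:R_1\le|z|\le R_2\},
\]
and let $r=|z|$. We denote the angle between $z$ and $\Gamma_k$ by $\phi\in[0,\pi]$.

\begin{Lemma}
\label{L3.2}
There are constants $R_0\ge 4$, $C_1>0$ with the following property. Let $R_0\le R_1<R_2$,
$B\ge e^{-R_1}$, $m\ge0$, and suppose that
\[
|q_{k-1}q_{k+1}|^{1/2}\le Br^m\quad\text{on }\Pi_k(R_1/2,2R_2).
\]
Put $\sigma=Br^{m+C_1}$. Then there is a continuous function $S$ on $\Pi_k(R_1,R_2)$ such
that $\log S$ is subharmonic in the interior,
$\sigma\le S\le\max(\sigma,\|F_k\|)$, and
\begin{equation}
\label{3.4}
\bigl|S-\|Q_k\|\bigr|\le\sigma\quad\text{if }|\Im z|\ge1 .
\end{equation}
\end{Lemma}
\begin{proof}
We drop the index $k$ on $Q,Q^\sharp,F$. Let
\[
G=\{z\in\Pi_k(R_1/2,2R_2):\Im z>0,\ \phi\ge r^{-4}\} .
\]
This is a closed topological disk, and $\kappa\le2r^5$ on it. By \eqref{3.1}, we can choose
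$C_1$ so that
\begin{equation}
\label{3.5}
\min(\|Q\|,\|Q^\sharp\|)\le\sigma/10
\end{equation}
on $G$ and on its reflection. Let $O=\{z\in\Pi_k(R_1,R_2):\|F\|>\sigma\}$. Call a point of
$O$ with $|\Im z|\ge1$ \textit{positive} if $\|Q\|>\|Q^\sharp\|$ and \textit{negative} if
$\|Q\|<\|Q^\sharp\|$. Equality is excluded by \eqref{3.5}.

We claim that no path in $O$ joins a positive point $z_+$ to a negative point $z_-$. If
there is such a path, then we can assume by symmetry that it lies in the closed upper half
plane. The compact set $\{z\in G:\|Q\|=\|Q^\sharp\|\}$ separates $z_+$ from $z_-$ in $G$.
So one of its components, $K$, does this too (apply \cite[Chapter V, Theorem 14.3]{New} to
the double of $G$). On $K$ we have $\|F\|\le\sigma/5$.

Push the path into $G$ by replacing $\phi$ with $\max(\phi,r^{-4})$. The new path meets
$K$ at a point $z_1$, which comes from a point $z_0\in O$. These two points are distinct,
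so $z_1$ is on the lower edge of $G$, and $|z_0-z_1|\le r^{-3}$, where $r=|z_1|\ge R_1$.
Let $D$ be the disk of radius $1/2$ about $z_1$. The set $G\setminus D$ is connected and
contains $z_\pm$, so $K$ is not contained in $D$. Thus $K$ meets every circle about $z_1$
of radius less than $1/2$.

The subharmonic function $\log(5\|F\|/\sigma)$ is at most $0$ on $K$, and at most $Cr$ on
$D$ by \eqref{3.2} and the lower bound on $B$. The Beurling--Nevanlinna theorem
\cite[Section 4.5]{Ran} now shows that its value at $z_0$ is at most
$Cr|z_0-z_1|^{1/2}\le Cr^{-1/2}$. If $R_0$ is large, this is less than $\log5$, which
contradicts $z_0\in O$. The claim is proved.

Put $S=\|F\|$ on the components of $O$ that contain a positive point, and $S=\sigma$
elsewhere. Since $\log\sigma$ is harmonic, $\log S$ is subharmonic. Let $|\Im z|\ge1$. If
$z$ is in one of the chosen components, then it is positive, and
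$|S-\|Q\||\le\|Q^\sharp\|\le\sigma$. If not, then $z$ is negative or $\|F\|\le\sigma$. In
both cases $\|Q\|\le2\sigma$ by \eqref{3.5}, and \eqref{3.4} holds again.
\end{proof}

We will use this lemma twice, first in a scaling limit in the sense of Azarin \cite{Az}.
Let $r_n\to\infty$ and $V_n=V(r_n)$. If $T$ is the transfer matrix of either system across
a fixed interval, then the subharmonic functions $V_n^{-1}\log|\Delta_k(T(r_nz))|$ vanish
at $0$ and are locally uniformly bounded above, by \eqref{2.4}, \eqref{2.6}. So a
subsequence converges in $L^1_{\mathrm{loc}}(\C)$ to a subharmonic function
\cite[Section 3.2]{Hor}. Off $\Gamma_k$, the convergence is locally uniform and the limit
is harmonic. By Lemma \ref{L2.2}, the limit is non-negative and additive with respect to
the interval. We only need finitely many such limits at a time, and we pass to
subsequences without further comment. In particular, we can define
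\[
g_k(z)=\lim_{n\to\infty}V_n^{-1}\log|q_k(r_nz)|,\quad z\notin\Gamma_k;\qquad g_0=g_N=0 .
\]

\begin{Lemma}
\label{L3.3}
(a) If $c>0$ and $g_{k-1}+g_{k+1}<-2c$ on $\Pi_k(\rho_1/2,2\rho_2)$, then $\max(g_k,-c)$
extends across $\Gamma_k$ to a subharmonic function on the interior of
$\Pi_k(\rho_1,\rho_2)$.

(b) Let $\rho\ge 1$, and suppose that for every $k$ we have $g_k(z)<0$ for
$1/(4\rho)\le|z|\le4\rho$, $z\notin\Gamma_k$. Then there is a $c>0$ such that, for all $k$
and all large $n$,
\[
\|Q_k(z)\|\le e^{-cV_n}\quad\text{if }r_n/\rho\le|z|\le\rho r_n,\ \dist(z,\Gamma_k)\ge1 .
\]
In particular, $g_k\le-c$ for $1/\rho\le|z|\le\rho$, $z\notin\Gamma_k$.
\end{Lemma}
\begin{proof}
(a) For large $n$, Lemma \ref{L3.2} applies with $R_i=\rho_ir_n$, $B=e^{-cV_n}$, $m=0$, and
produces functions $S_n$. The subharmonic functions $h_n=V_n^{-1}\log S_n(r_nz)$ are
uniformly bounded, by \eqref{3.2}. They converge to $\max(g_k,-c)$ off the real axis, by
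\eqref{3.1}, \eqref{3.4}. So they converge in $L^1_{\mathrm{loc}}$ to a subharmonic
extension $h$ of this function.

(b) Since $N\ge3$, at least one of $g_{k\pm1}$ is continuous and negative on
$\Pi_k(1/(4\rho),4\rho)$, and the other one is not positive. So (a) applies with
$\rho_2=1/\rho_1=2\rho$ and some $c>0$. The function $h$ is negative almost everywhere,
hence everywhere, by the maximum principle. By Hartogs's lemma \cite[Section 3.2]{Hor}, the
$h_n$ are eventually below a negative constant on the compact set $1/\rho\le r\le\rho$,
$\phi\le\pi/3$. As $\|Q_k\|\le2S_n$ for $|\Im z|\ge 1$, this proves the claim for
$\phi\le\pi/3$. For $\phi\ge\pi/3$, it follows from \eqref{3.1} and uniform convergence.
\end{proof}

We can now prove the maximum principle. It converts rough information along one sequence
of scales into a polynomial bound at all scales.

\begin{Proposition}
\label{Pmax}
There is a constant $C_0$, independent of $s,t$, with the following property. Suppose that
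for some sequence $r_n\to\infty$ and every $k$ we have $g_k(z)<0$ for $1/8\le|z|\le8$,
$z\notin\Gamma_k$. Then, for every $k$,
\begin{equation}
\label{star}
|q_k(z)|\le|z|^{C_0}\quad\text{if }|z|\ge R_0,\ \dist(z,\Gamma_k)\ge1 .
\end{equation}
\end{Proposition}
\begin{proof}
By \eqref{3.1}, $|q_k|\le r^{C_2}\|Q_k\|$ if $\dist(z,\Gamma_k)\ge1$. Let $A=C_1+C_2+1$ and
$m_k=Ak(N-k)$, so that $(m_{k-1}+m_{k+1})/2=m_k-A$. Take $R=r_n$ with $n$ large. Let
$B_0=B_N=1$, and let $B_k$ be the smallest number $\ge1$ with
\[
|q_k|\le B_kr^{m_k}\quad\text{on }-\Pi_k(R_0/2,4R).
\]
Note that $-\Pi_{k\pm1}=\Pi_k$. So, for fixed $k$, we can apply Lemma \ref{L3.2} with
$R_1=R_0$, $R_2=2R$, $B=(B_{k-1}B_{k+1})^{1/2}$, and $m=m_k-A$.

Put $p=m+C_1+1=m_k-C_2$. The functions $W_1=Sr^{-p}$ and $W_2=\|Q_k\|r^{-p}$ are
subharmonic on their domains, and $|W_1-W_2|\le B/r$ where both are defined and
$|\Im z|\ge1$. We glue them together by setting
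\[
W=\begin{cases}
W_1+8Br^{-1}\cos\phi, & \phi\le\pi/3,\\
\max\bigl(W_1+8Br^{-1}\cos\phi,\ W_2+2Br^{-1}\bigr), & \pi/3\le\phi\le\pi/2,\\
W_2+2Br^{-1}, & \phi\ge\pi/2 .
\end{cases}
\]
The added terms are subharmonic. The first entry of the maximum is the larger one near
$\phi=\pi/3$, and the second one is larger near $\phi=\pi/2$. So $W$ is continuous on the
annulus $R_0\le r\le2R$ and subharmonic inside. Moreover, $W\ge W_2$ if
$\dist(z,\Gamma_k)\ge1$.

On the circle $r=R_0$, we have $W\le CB$. By Lemma \ref{L3.3}(b), we also have $W\le CB$
for $R/2\le r\le2R$, $\dist(z,\Gamma_k)\ge1$. To close the gap at $\Gamma_k$, consider the
rectangle in $\Pi_k$ given by $|\Im z|\le1$, $2R/3\le|\Re z|\le4R/3$. On its short sides,
$W\le CB+\exp(CR^{1/N})$, by \eqref{3.2}. Seen from a point with $r=R$, these sides have
harmonic measure $O(e^{-cR})$. So $W\le CB$ on the whole circle $r=R$ if $n$ is large, and
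then on the annulus $R_0\le r\le R$. Consequently,
\begin{equation}
\label{3.7}
|q_k|\le C(B_{k-1}B_{k+1})^{1/2}r^{m_k}\quad\text{if }R_0\le r\le R,\
\dist(z,\Gamma_k)\ge1 .
\end{equation}

On $-\Pi_k$, we have $|q_k|\le C$ for $R_0/2\le r\le R_0$, and $|q_k|\le1$ for
$R\le r\le4R$ by our assumption. Thus $B_k\le C(B_{k-1}B_{k+1})^{1/2}$, with $C$
independent of $s,t,n$. This says that $\log B_k-k(N-k)\log C$ is convex in $k$. It
vanishes at $k=0,N$, so $B_k\le C^{k(N-k)}$. Insert this into \eqref{3.7} and let
$n\to\infty$.
\end{proof}

By Lemma \ref{L2.2}, we can increase $C_0$ so that \eqref{star} always holds when $s=L$,
and the same bound on $1/q_k$ always holds when $s=0$. We also take $C_0$ large enough for
the version of the Proposition with the systems exchanged.

\section{Uniqueness}
We now assume in addition that the first system is diffuse. The main step is to match the
points of the two systems. We compare them through the matrix $\wt YY^{-1}$, as in the
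method of spectral mappings \cite{Lei,Yur}.

\begin{Proposition}
\label{Pmatch}
There is a continuous non-decreasing function $s:[0,\wt L]\to[0,L]$, with $s(0)=0$ and
$s(\wt L)=L$, such that $\wt T(t;z)T(s(t);z)^{-1}$ is a polynomial in $z$ whose degree is
bounded independently of $t$.
\end{Proposition}
\begin{proof}
We write $q_k(s,t)$ to display the two points. Fix $t$. Condition \eqref{star} is closed
in $(s,t)$. So there is a smallest $s=s_+$ for which it holds for all $q_k(s,t)$, and a
largest $s=s_-$ for which it holds for all $1/q_k(s,t)$. By \eqref{D1}, \eqref{D2},
\eqref{2.6},
\begin{equation}
\label{4.1}
T_{11}(x';r)/T_{11}(x;r)\text{ grows faster than any power of }r\text{ if }x'>x .
\end{equation}
So $s_-\le s_+$. We claim that $s_-=s_+$.

Suppose that $s_-<s_+$. Given a sequence $r_n\to\infty$, consider the limits
\begin{gather*}
u_k=-\lim V_n^{-1}\log|q_k(s_+,t)(r_nz)|,\quad
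v_k=\lim V_n^{-1}\log|q_k(s_-,t)(r_nz)|,\\
\omega_k^I=\lim V_n^{-1}\log|\Delta_k(T(I;r_nz))|,\quad
\chi(\rho)=\lim V(r_n\rho)/V_n .
\end{gather*}
The functions $u_k,v_k$ are non-negative and harmonic off $\Gamma_k$, so each of them is
positive or identically zero. Their sum is $\omega_k^{[s_-,s_+]}$. The function $\chi$ is
positive and increasing, $\chi(1)=1$, and $\chi(2\rho)\le2\chi(\rho)$. By \eqref{D1},
$\chi(0+)=0$. From \eqref{2.4}, \eqref{2.5}, \eqref{D2}, we obtain
\begin{equation}
\label{4.2}
0\le\omega^I_k(z)\le N\eta(I)\chi(|z|),\qquad
\omega_k^I(\epsilon_k\rho)\ge c_I\chi(\rho),
\end{equation}
with $c_I>0$ if $|I|>0$.

\textit{Step 1: some $u_k$ and some $v_l$ vanish identically.} If all $u_k$ are positive,
then Lemma \ref{L3.3}(b) gives $u_k\ge c>0$ for $1/8\le|z|\le8$. Let $I=[s,s_+]$ with
$s<s_+$. If $I$ is short, then $\omega_k^I<c$ on this annulus, by \eqref{D3} and
\eqref{4.2}. The limits for the pair $(s,t)$ are $g_k=-u_k+\omega_k^I$, and these are
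negative there. Proposition \ref{Pmax} now contradicts the minimality of $s_+$. The
argument for the $v_l$ is the same, with $1/q_k$ in place of $q_k$ and $I=[s_-,s]$.

Call an index $l$ \textit{large} if $u_l(\epsilon_l\rho)\ge c\chi(\rho)$ for some $c>0$ and
all $\rho>0$. If $v_l\equiv0$, then $l$ is large, by \eqref{4.2}. So Step 1 shows that some
indices are large and some are not. The next step contradicts this.

\textit{Step 2: if $l$ is large and $k=l\pm1\in\{1,\dots,N-1\}$, then $k$ is large.} If
not, then $u_k(\epsilon_k\rho_j)/\chi(\rho_j)\to0$ for suitable $\rho_j>0$. Replace $r_n$
by the sequence $r_{n_j}\rho_j$, with $n_j$ increasing sufficiently fast. For the new
limits, $l$ is still large, and $u_k(\epsilon_k)=0$, so $u_k\equiv0$. The half plane
$\Pi_k$ is bisected by the ray $\epsilon_l\R_+$, so by Harnack's inequality there is a
$c>0$ with
\[
u_l(z)>8c\chi(|z|),\quad z\in\Pi_k\setminus\{0\} .
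\]

If $s_+=L$, then Lemma \ref{L2.2} shows that
$u_j=\lim V_n^{-1}\log\|\wt Z(r_nz)^{(j)}\|$ off the real axis. By \eqref{2.1}, we
cannot have $u_k\equiv0$ and $u_l>0$.

If $s_+<L$, take $I=[s_+,s]$ with $s>s_+$ and $2N\eta(I)<c$. The limits for the pair
$(s,t)$ are $g_j=-u_j-\omega_j^I\le0$. For every $\rho>0$, we have
\begin{align*}
g_{k-1}+g_{k+1}\le-u_l&<-2c\chi(\rho)&&\text{on }\Pi_k(\rho/4,4\rho),\\
g_k=-\omega_k^I&>-c\chi(\rho)&&\text{on }\Pi_k(\rho/2,2\rho)\setminus\Gamma_k .
\end{align*}
By Lemma \ref{L3.3}(a), $-\omega_k^I$ extends subharmonically across
$\Gamma_k\setminus\{0\}$. Since $\omega_k^I$ is itself subharmonic, it is harmonic on
$\C\setminus\{0\}$. Being non-negative, it is constant, and the constant is zero because
$\chi(0+)=0$. This contradicts the lower bound in \eqref{4.2} and completes Step 2.

We have shown that $s_-=s_+=:s(t)$. This is the only $s$ for which all $q_k(s,t)^{\pm1}$
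satisfy \eqref{star}. So the graph of $s$ is closed, and $s$ is continuous. Since
$q_k(0,0)=q_k(L,\wt L)=1$, it has the stated values at the endpoints. It is non-decreasing
by \eqref{4.1}, because $\wt T_{11}(t;r)$ is non-decreasing in $t$. Finally, Lemma
\ref{L3.1}(a) gives $\|\wt T(t;z)T(s(t);z)^{-1}\|\le|z|^C$ for large imaginary $z$. This
entire function has order less than $1$, so it is a polynomial of degree at most $C$, by
the Phragm\'en--Lindel\"of principle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmain}]
It remains to show that these polynomials are trivial. We parametrize the graph of $s(t)$
by $y=s+t$. Then $s(y)$, $t(y)$ are Lipschitz, and $t(y)$ is strictly increasing. The
matrix $P(y)=\wt T(t(y))T(s(y))^{-1}$ is absolutely continuous and solves
\[
P'=\wt BP-PB,\quad P(0)=1 .
\]
Here $B=\sum b_jE_j$ with $b_j=a_j(s(y))s'(y)$, and $\wt B$ is defined analogously.

Give $z^me_ie_j^t$ the \textit{weight} $mN+j-i$. Weights add under multiplication, and
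each $E_j$ has weight $1$. So $P=1+p_1+p_2+\cdots$ is a sum of a bounded number of terms,
with $p_d$ of weight $d$, and
\begin{equation}
\label{4.3}
p_{d+1}'=\wt Bp_d-p_dB,\qquad p_0=1 .
\end{equation}
Let $\Sigma$ be the support of the measure $ds(y)$, together with the point $0$. Let $d$
be the largest weight that occurs in $P(y)$ for some $y\in\Sigma$, and suppose that
$d\ge1$.

In each row and each column of $p_d$, only one entry can be non-zero. Let $\pi_i(y)$ be the
value at $z=1$ of this entry in row $i$. Since $p_{d+1}=0$ on $\Sigma$, its derivative
vanishes almost everywhere on $\Sigma$. So, with indices taken modulo $N$,
\begin{equation}
\label{4.4}
\wt Bp_d=p_dB,\quad\text{that is,}\quad\wt b_i\pi_{i+1}=\pi_ib_{i+d},\quad
\text{a.e.\ on }\Sigma .
\end{equation}

For some $i$ there is an open interval on which $\pi_i\ne0$ and $s$ is not constant. No
$a_j$ vanishes almost everywhere on an interval $I$, since that would make $V_I=0$. So
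$b_{i+d}>0$ on a subset of positive measure of our interval, and almost all of this subset
lies in the support of $ds$. By \eqref{4.4}, there is a subinterval on which also
$\pi_{i+1}\ne0$ and $s$ is still not constant. Continuing in this way, we find a
$y_1\in\Sigma$ at which all $\pi_i$ are non-zero. Since $p_d(0)=0$, there is a largest
$y_0<y_1$ with $\prod\pi_i(y_0)=0$.

We claim that $(y_0,y_1]\subseteq\Sigma$. Otherwise $\Sigma$ has a gap $(y_2,y_3)$ with
$y_0<y_3\le y_1$. As $s$ is constant on the gap, we have $P(y_2)=AP(y_3)$, where
$A=\wt T([t(y_2),t(y_3)])^{-1}$. This equation shows that $A$ is a polynomial. Its term of
weight $1$ is $-\sum E_j\int\wt a_j\ne0$. The product of the top term of $A$ with the
invertible matrix $p_d(y_3)$ is then a non-zero term of $P(y_2)$ of weight larger than $d$.
This is impossible because $y_2\in\Sigma$.

So \eqref{4.4} holds almost everywhere on $(y_0,y_1)$. At $z=1$, we obtain from
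\eqref{4.3}, \eqref{4.4} that
\begin{align*}
(\log|\det p_d|)'&=\tr\bigl(p_d^{-1}\wt Bp_{d-1}-p_d^{-1}p_{d-1}B\bigr)\\
&=\tr\bigl(Bp_d^{-1}p_{d-1}-p_d^{-1}p_{d-1}B\bigr)=0 .
\end{align*}
This contradicts $\det p_d(y_0)=0$. We conclude that $P=1$ on $\Sigma$.

Every $x\in[0,L]$ is of the form $s(y)$ with $y\in\Sigma$, so $T(x)=\wt T(t)$ for some
$t$. The terms of weight $1$ give
\begin{equation}
\label{4.5}
\int_0^xa_j=\int_0^t\wt a_j,\quad j=1,\dots,N .
\end{equation}
Summing over $j$, we see that $t=x$. So $\wt L\ge L$ and $\wt a=a$ on $(0,L)$. Finally,
$\wt T([L,\wt L])=\wt XX^{-1}$ is lower triangular. Its entries $(j,j+1)$ at $z=0$ are
$\int_L^{\wt L}\wt a_j$, so $\wt a_j=0$ on $(L,\wt L)$ for $j<N$.
\end{proof}

\section{Exponential orders and types}
We now prove Theorems \ref{Ttype}, \ref{Tsing}, and then Corollary \ref{Cor}. The first of
these extends the Krein--de~Branges type formula. Since we only need it on the positive
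axis, the proof is short.

\begin{proof}[Proof of Theorem \ref{Ttype}]
Let $\zeta=r^{1/N}>0$. By \eqref{2.4}, the logarithm of the norm of the transfer matrix of
\eqref{2.2} across $I$ equals $V_I(r)+O(\log r)$. The solution with initial value
$(1,\dots,1)$ is positive, and the inequality of the arithmetic and geometric means gives
\[
\Bigl(\log\prod v_j\Bigr)'=\zeta\sum a_j\frac{v_{j+1}}{v_j}
\ge N\zeta(a_1\cdots a_N)^{1/N}.
\]
This proves the lower bound.

For the upper bound, let $c_j$ be positive step functions and $\gamma=(\prod c_j)^{1/N}$.
On each step, we rescale the $v_j$ by constants so that the coefficients of \eqref{2.2}
become $\zeta\gamma a_j/c_j$. The cost of these rescalings is independent of $\zeta$.
Gronwall's inequality in the maximum norm shows that
\[
\limsup_{r\to\infty}r^{-1/N}V_I(r)\le\int_I\gamma\max_j(a_j/c_j)\,dx .
\]
Let $c_j\to a_j+\varepsilon$ almost everywhere, with
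$\varepsilon\le c_j\le1+\varepsilon$. In the limit, the integral is at most
$\int_I\prod(a_j+\varepsilon)^{1/N}$. Now let $\varepsilon\to0$. Conditions
\eqref{D1}--\eqref{D3} follow at once from the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tsing}]
The assumptions imply that the $\mu_j$ and $\nu$ are continuous and give positive mass to
every interval. The change of variable from the introduction is thus a homeomorphism, and
we can work on $[0,1]$.

Let $I$ be dyadic, and let $r$ be so large that $r\prod\mu_j(I)>1$. Partition $I$ into the
maximal dyadic intervals $J$ with $r\prod\mu_j(J)\le1$. These satisfy
$r\prod\mu_j(J)\ge c^N$, so $\nu(J)\asymp r^{-\rho}$, and their number is
$n\asymp\nu(I)r^\rho$. Here and below, the constants are independent of $I$ and $r$. We
claim that $V_I(r)\asymp n$.

Each $J$ contains $N$ consecutive dyadic intervals, each of which carries a fixed
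proportion of every $\mu_j(J)$. So the term of the Picard series that is linear in $r$
gives $T_{11}(J;r)\ge1+c'$. By \eqref{2.6}, $V_I(r)\gtrsim n$.

For the upper bound, we attach a norm to each dyadic interval $J$. Let
$\gamma=(r\prod\mu_j(J))^{1/N}$, $d_1=1$, $d_{j+1}=d_j\gamma/\mu_j(J)$, and
$\|u\|_J=\max|u_j|/d_j$. In the variables $u_j/d_j$, each of the $N$ coefficient measures
has mass $\gamma$ on $J$. So $\|T(J;r)\|_J\le e^N$ for the intervals of our partition. The
norms of an interval and of its halves are uniformly equivalent. We can reassemble $I$ by
joining two halves $n-1$ times, and each time we lose a constant factor. Hence
$T_{11}(I;r)\le\|T(I;r)\|_I\le C^n$.

So $V_I(r)\asymp\nu(I)r^\rho$ for large $r$. This gives the order and \eqref{D1}. It also
gives \eqref{D2}, \eqref{D3}, by \eqref{2.6}, since every interval contains a dyadic one
and is covered by at most two adjacent dyadic intervals of comparable length.
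\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
Two systems with the same transfer matrix have the same Weyl matrix. They also have the
same length, as in \eqref{4.5}. So they are equal if one of them is diffuse. Part (a)
follows by applying this to the concatenation of the systems that produce $X_1$ and $X_2$.
Part (b) follows by compactness, since $T(L;z)$ depends continuously on $a$.

For the same reason, and for each $\varepsilon>0$, the set of those $a$ that share their
transfer matrix with a system at distance at least $\varepsilon$ is closed. So the set in
part (c) is a $G_\delta$. It is dense because it contains all systems with positive
coefficients, by Theorem \ref{Ttype}.
\end{proof}

\end{document}
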